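\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\del}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\xra}{\xrightarrow}
\DeclareMathOperator{\uc}{uc}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Kos}{Kos}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
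\newtheorem{introthm}{Theorem}
\newtheorem{applemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{section}

\title[Exponential bounds for Ulrich complexity]{Exponential lower bounds for the Ulrich complexity of hypersurfaces and of the permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rank of an Ulrich bundle on a smooth complex hypersurface of degree at least two is bounded below by an exponential function of the dimension, uniformly in the degree. We also show that the singular locus of the $m\times m$ permanent has codimension greater than $m/3$. It follows that the Ulrich complexity of the permanent grows at least exponentially, which solves a problem of Bl\"aser, Eisenbud, and Schreyer. The first result is the rank conjecture of Buchweitz, Greuel, and Schreyer for Ulrich bundles, with a smaller base of the exponential. Its proof compares a cyclic tensor power of a matrix factorization with the Koszul complexes on the variables and on the partial derivatives.
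\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A complex form $f$ of degree $d\geqslant 2$ is seldom the determinant of a matrix of linear forms, but some power of it always is. Indeed, by Herzog, Ulrich, and Backelin \cite{HUB}, there are an integer $r\geqslant 1$ and $rd\times rd$ polynomial matrices $A$ and $B$, where the entries of $A$ are linear forms, such that
\[
AB=BA=f\cdot I\qquad\text{and}\qquad \det A=f^r\,.
\]
The least such $r$ is the \emph{Ulrich complexity} $\uc(f)$, introduced by Bl\"aser, Eisenbud, and Schreyer \cite{BES}. If $f$ defines a smooth projective hypersurface, then $\uc(f)$ is the least rank of an Ulrich bundle on it; see \cite{Beauville}.

The generic determinant has Ulrich complexity one. The problem motivating \cite{BES} is to show that the Ulrich complexity of the generic $m\times m$ permanent $\per_m$ grows exponentially with $m$, as a counterpart of Valiant's conjecture on determinantal complexity. Lower bounds are expected to come from the singular locus. Write $\sigma(f)$ for the height of the ideal generated by the partial derivatives of $f$, so that a smooth hypersurface in $\PP^{n-1}$ has $\sigma(f)=n$. In 1987, Buchweitz, Greuel, and Schreyer \cite{BGS} conjectured an exponential lower bound for the ranks of nonfree maximal Cohen--Macaulay modules over hypersurfaces. For Ulrich complexity it predicts
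\begin{equation}\label{e:conjecture}
\uc(f)\geqslant 2^{\lceil \sigma(f)/2\rceil-2}\,;
\end{equation}
see also \cite{BES}.

The conjecture holds for quadrics, where it is sharp \cite{BEH,Knorrer}, and Erman \cite{Erman} proved it for generic polynomials of given degree and strength. For an arbitrary smooth hypersurface, the earlier bounds known to us grow at most linearly with the dimension. A theorem of Bruns \cite{Bruns} gives $\uc(f)\geqslant(\sigma(f)-2)/2$; refinements are due to Tripathi \cite{Tripathi} in low rank, and to Lopez and Raychaudhury \cite{LR} for Ulrich bundles. The permanent presents a second difficulty, since its singular locus is poorly understood. Von zur Gathen \cite{vzG} proved that $\sigma(\per_m)\geqslant 5$ for $m\geqslant 3$, and this constant was improved by Boralevi, Carlini, Micha\l{}ek, and Ventura \cite{BCMV}.

In this paper we address both difficulties. Our main result, proved in Subsection~\ref{subsec:main}, is an exponential bound that does not depend on the degree.

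\begin{introthm}\label{intro:main}
Let $f$ be a complex form of degree at least two, and set $\sigma=\sigma(f)$. Then
\[
\uc(f)\geqslant \frac{(1.14)^{\sigma}}{7\,(\sigma+14)^{4/3}}\,.
\]
In particular, this bound, with $\sigma=n$, applies to the rank of every Ulrich bundle on a smooth hypersurface of degree at least two in $\PP^{n-1}$.
\end{introthm}

The next result, which combines Theorem~\ref{t:singular} and Corollary~\ref{cor:permanent}, solves the problem on the permanent.

\begin{introthm}\label{intro:permanent}
For each $m\geqslant 2$ one has $\sigma(\per_m)>m/3$. Consequently, $\uc(\per_m)\geqslant(1.04)^m$ for all sufficiently large $m$.
\end{introthm}

The base in Theorem~\ref{intro:main} is smaller than the base $\sqrt2$ in \eqref{e:conjecture}, and we do not prove \eqref{e:conjecture} in every degree. In even degree, a short integrality argument given in Subsection~\ref{subsec:even} does yield the predicted base.

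\begin{introthm}\label{intro:even}
If $f$ has even degree $d$, then $2^{\lceil\sigma(f)/2\rceil-1}$ divides $d\cdot\uc(f)$. In particular, \eqref{e:conjecture} holds whenever $d\equiv 2\pmod 4$.
\end{introthm}

\subsection{Methods}

Our method has a parallel in the work of Diethorn, Jeffries, Miller, Packauskas, Pollitz, Rahmati, and Vassiliadou \cite{DJMPPRV} on differential operators of an isolated hypersurface singularity. They control matrix factorizations by means of two Koszul complexes, one on the variables and one on the partial derivatives of $f$, and they pass between the two by differentiating the Euler identity. We use the same two complexes, with the identity $AB=f\cdot I$ in the role of the Euler identity. Here the two Koszul complexes serve to measure a given matrix factorization.

\subsubsection{Two estimates for one complex}
Suppose that $f$ has an isolated singularity in $n$ variables, and that $(A,B)$ has size $N$. Let $\omega=e^{2\pi\ii/k}$, where $k\geqslant2$. The tensor product of the matrix factorizations $(A,\omega^jB)$, for $0\leqslant j<k$, factors $\sum_j\omega^jf=0$, and so it is a two-periodic complex $P$. Rotating the factors and simultaneously rescaling the variables by $\lambda=e^{2\pi\ii/kd}$ gives an automorphism of $P$. The Koszul complex on the variables computes its trace on homology, while the Koszul complex on the partial derivatives bounds the dimension of the homology. The outcome is
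\[
\frac{N\,|1-\lambda^k|}{|1-\lambda|^n}\ \leqslant\ \dim_\C H(P)\ \leqslant\ (2N)^k\Big(\frac{d-1}{2}\Big)^n\,.
\]
As $|1-\lambda|^{-1}\geqslant kd/2\pi$, any fixed $k>\pi$ forces $N$ to be exponential in $n$. To bound the rank $r=N/d$ uniformly in $d$, we refine the upper estimate by working on a complete intersection of dimension $k$.

Playing the trace of a permutation of tensor factors against a bound on homology is the idea of Walker's proof of the total rank conjecture \cite{Walker}. Cyclic powers of matrix factorizations were studied by Brown, Miller, Thompson, and Walker \cite{BMTW}.

\subsubsection{Specializing the permanent}
If the singular locus of the permanent had small codimension, then a general matrix could be moved into it by changing a few entries. We compactify the space of these changes, which lets us replace a large block of the matrix by a block of ones. The equations then degenerate to ones governed by elementary symmetric polynomials.

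\subsection{Convention}
We work over $\C$. The three theorems above hold over every field of characteristic zero, because a matrix factorization is defined over a finitely generated subfield, and such a field embeds in $\C$. Tensor products of $\Z/2$-graded objects obey the Koszul sign rule.

\subsection{Outline}
Section~\ref{sec:background} sets up matrix factorizations and proves one lemma for each of the two Koszul complexes. Section~\ref{sec:cyclic} constructs the complex $P$, bounds the sizes of graded matrix factorizations, and proves Theorem~\ref{intro:even}. Sections~\ref{sec:rank} and~\ref{sec:permanent} are devoted to Theorems~\ref{intro:main} and~\ref{intro:permanent}, respectively. An elementary estimate for vector bundles on projective space is deferred to Appendix~\ref{appendix}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}\label{sec:background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

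The following notation is in force through Section~\ref{sec:rank}, except where we explicitly allow an arbitrary form.

\begin{notation}\label{n:main}
Let $Q=\C[x_1,\dots,x_n]$, with $n\geqslant3$, and let $\m=(x_1,\dots,x_n)$. Let $f\in Q$ be a form of degree $d\geqslant2$ defining a smooth hypersurface $X\subseteq\PP^{n-1}$. Its partial derivatives $f_1,\dots,f_n$ are a regular sequence. If $J$ is the ideal they generate, then $Q/J$ has dimension $(d-1)^n$ over $\C$ and vanishes in degrees greater than $n(d-2)$.
\end{notation}

\subsection{Matrix factorizations and Ulrich bundles}

A general reference for this subsection is \cite{Eisenbud}.

\begin{chunk}\label{c:mf}
A \emph{graded matrix factorization of $f$ of size $N$} consists of graded free $Q$-modules $F^0$ and $F^1$ of rank $N\geqslant1$, a map $A\colon F^1\to F^0$ of degree $0$, and a map $B\colon F^0\to F^1$ of degree $d$, such that $AB$ and $BA$ are multiplication by $f$. We regard $A$ and $B$ as odd operators on $F=F^0\oplus F^1$, extending them by zero. Thus $A^2=B^2=0$ and $AB+BA=f$. Writing $F^0=\bigoplus_j Q(-a_j)$ and $F^1=\bigoplus_j Q(-b_j)$, we set
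\[
\chi_F(z)=\sum_j z^{a_j}-\sum_j z^{b_j}\,.
\]
The factorization is \emph{reduced} if the entries of $A$ and $B$ lie in $\m$. It is \emph{linear} if $F^0=Q^N$ and $F^1=Q(-1)^N$, in which case $\chi_F(z)=N(1-z)$.
\end{chunk}

\begin{chunk}\label{c:ulrich}
Let $F$ be linear. The module $\coker A$ is maximal Cohen--Macaulay over $Q/(f)$, so it defines a vector bundle $\cE$ on $X$. The bundles so obtained are the Ulrich bundles. As $f$ is irreducible, $\det A$ is a scalar multiple of $f^r$ for some $r$, and then $N=rd$ and $\rank\cE=r$. There is an exact sequence
\begin{equation}\label{e:periodic}
\cdots\xra{B}\cO_X(-d-1)^N\xra{A}\cO_X(-d)^N\xra{B}\cO_X(-1)^N\xra{A}\cO_X^N\to\cE\to0\,.
\end{equation}
It is locally split, so it remains exact on every closed subscheme of $X$. The kernel of $A\colon\cO_X(-1)^N\to\cO_X^N$ is $\cE(-d)$; in particular, $\cE$ is a subbundle of $\cO_X(d-1)^N$.
\end{chunk}

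\begin{chunk}\label{c:reduction}
Let $g$ be an arbitrary form of degree $d\geqslant2$ with $\sigma(g)\geqslant3$. A general linear subspace of dimension $n=\sigma(g)$ meets the zero set of the partial derivatives of $g$ only at the origin. By Bertini's theorem, the restriction $f$ of $g$ to this subspace is as in Notation~\ref{n:main}. Restricting matrices shows that $f$ has a linear matrix factorization of size $d\cdot\uc(g)$.
\end{chunk}

\subsection{The two Koszul complexes}

By a \emph{periodic complex} we mean a $\Z/2$-graded free $Q$-module $P$ of finite rank with an odd $Q$-linear operator of square zero. For such a complex, or a quotient of one, we write $h(P)=\dim_\C H(P)$, counting both parities. The supertrace $\str$ of an even operator is its trace on the even part minus its trace on the odd part.

The first lemma describes the effect of $\Kos^Q(x_1,\dots,x_n)$. It is a fixed point formula; compare the equivariant Riemann--Roch theorem of Polishchuk and Vaintrob \cite{PV}.

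\begin{lemma}\label{l:variables}
Let $P$ be a periodic complex with $h(P)<\infty$, and let $\lambda\in\C^\times$. Let $\theta$ be an even $\C$-linear operator on $P$ that commutes with the differential and satisfies $\theta x_j=\lambda x_j\theta$ for all $j$. Then
\[
(1-\lambda)^n\str\big(\theta\mid H(P)\big)=\str\big(\theta\mid P/\m P\big)\,.
\]
\end{lemma}

\begin{proof}
Set $P^{(j)}=P/(x_1,\dots,x_j)P$. The operators $\lambda\theta$, $\theta$, and $\theta$ form an endomorphism of the exact sequence
\[
0\to P^{(j-1)}\xra{x_j}P^{(j-1)}\to P^{(j)}\to0\,.
\]
By induction on $j$, the six-term exact sequence in homology consists of finite-dimensional spaces. It gives
\[
\str\big(\theta\mid H(P^{(j)})\big)=(1-\lambda)\str\big(\theta\mid H(P^{(j-1)})\big)\,.
\]
Finally, $P^{(n)}=P/\m P$ is finite-dimensional, so $\theta$ has the same supertrace on it as on its homology.
\end{proof}

The second lemma describes the effect of $\Kos^Q(f_1,\dots,f_n)$.

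\begin{lemma}\label{l:partials}
Let $P$ be a periodic complex on which multiplication by each $f_j$ is nullhomotopic. Let $g_1,\dots,g_n$ be a basis of the $\C$-span of $f_1,\dots,f_n$, and set $P^{[s]}=P/(g_1,\dots,g_s)P$. Then the natural maps $H(P^{[s-1]})\to H(P^{[s]})$ are injective, and $h(P^{[s]})=2^sh(P)$. In particular,
\[
h(P)\leqslant \Big(\frac{d-1}{2}\Big)^n\rank_QP\,.
\]
\end{lemma}

\begin{proof}
The element $g_s$ is regular on $P^{[s-1]}$. It acts as zero on $H(P^{[s-1]})$, since a $Q$-linear homotopy passes to the quotient. Hence there is an exact sequence of vector spaces
\[
0\to H(P^{[s-1]})\to H(P^{[s]})\to H(P^{[s-1]})\to0\,.
\]
This proves the first two assertions. The last one follows from $h(P^{[n]})\leqslant\dim_\C P/JP=(d-1)^n\rank_QP$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cyclic powers of a matrix factorization}\label{sec:cyclic}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

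In this section $F$ is a graded matrix factorization of $f$ of size $N$. It need not be linear.

\subsection{A periodic complex with a symmetry}

We first construct a complex to which both of the preceding lemmas apply.

\begin{chunk}\label{c:P}
Fix $k\geqslant2$ and $\omega\in\C$ with $\omega^k=1$ and $\omega\neq1$. Let $P=F^{\otimes k}$, where the tensor product is over $Q$ and the factors are indexed by $\Z/k$. Write $A_j$ and $B_j$ for the operators $A$ and $B$ acting on the $j$th factor, and set
\[
\alpha=\sum_jA_j\,,\qquad\beta=\sum_j\omega^jB_j\,,\qquad\del=\alpha+\beta\,.
\]
Odd operators on different factors anticommute. Therefore
\[
\alpha^2=\beta^2=0\qquad\text{and}\qquad\alpha\beta+\beta\alpha=\sum_j\omega^jf=0\,.
\]
Thus $(P,\del)$ is a periodic complex of rank $(2N)^k$.

For $\mu\in\C^\times$, let $\tau_\mu$ be the operator that multiplies the elements of $P$ of internal degree $t$ by $\mu^t$. As $\alpha$ has degree $0$ and $\beta$ has degree $d$,
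\begin{equation}\label{e:scaling}
\tau_\mu\,\del\,\tau_\mu^{-1}=\alpha+\mu^d\beta\,.
\end{equation}
\end{chunk}

\begin{lemma}\label{l:homotopy}
Multiplication by each partial derivative of $f$ is nullhomotopic on $P$.
\end{lemma}

\begin{proof}
We use the standard homotopy. Set $D=A+B$, choose a basis of $F$, and let $D'$ be the entrywise derivative of $D$ with respect to $x_i$. Differentiating $D^2=f$ gives $DD'+D'D=f_i$. Let $D'_0$ be $D'$ acting on the factor of $P$ indexed by $0$. The summand of $\del$ belonging to that factor is $A_0+B_0$, and the other summands anticommute with $D'_0$. Hence $\del D'_0+D'_0\del=f_i$.
\end{proof}

\begin{proposition}\label{p:lower}
If $\lambda\in\C$ satisfies $\lambda^d=\omega$, then
\[
h(P)\geqslant\frac{|\chi_F(\lambda^k)|}{|1-\lambda|^n}\,.
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{l:partials} and~\ref{l:homotopy}, $h(P)$ is finite. Let $\gamma$ be the cyclic permutation of the factors of $P$, with Koszul signs, such that $\gamma A_j\gamma^{-1}=A_{j+1}$ and $\gamma B_j\gamma^{-1}=B_{j+1}$. Set $\theta=\gamma\tau_\lambda$. From \eqref{e:scaling} we obtain
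\[
\theta\,\del\,\theta^{-1}=\sum_j\big(A_{j+1}+\omega^{j+1}B_{j+1}\big)=\del\,.
\]
Moreover $\theta x_j=\lambda x_j\theta$, so Lemma~\ref{l:variables} applies.

Choose a homogeneous basis of $F/\m F$. In the induced basis of $P/\m P$, only the vectors $v\otimes\dots\otimes v$ contribute to the trace of $\theta$. If $v$ is even of degree $a$, the contribution to the supertrace is $\lambda^{ka}$. If $v$ is odd of degree $b$, then $\gamma$ introduces the sign $(-1)^{k-1}$ and the parity introduces the sign $(-1)^k$, so the contribution is $-\lambda^{kb}$. It follows that
\[
\str\big(\theta\mid H(P)\big)=\frac{\chi_F(\lambda^k)}{(1-\lambda)^n}\,.
\]
The operators $\gamma$ and $\tau_\lambda$ commute and have finite order. The eigenvalues of $\theta$ are therefore roots of unity, and the left side has absolute value at most $h(P)$.
\end{proof}

\subsection{The size of a graded matrix factorization}

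Comparing the two estimates for $h(P)$ gives the basic inequality.

\begin{theorem}\label{t:size}
Let $k\geqslant2$, and let $\lambda\in\C$ satisfy $\lambda^{kd}=1$ and $\lambda^d\neq1$. Then
\[
|\chi_F(\lambda^k)|\leqslant(2N)^k\Big(\frac{(d-1)\,|1-\lambda|}{2}\Big)^n\,.
\]
\end{theorem}

\begin{proof}
Form $P$ with $\omega=\lambda^d$, and combine Proposition~\ref{p:lower} with Lemmas~\ref{l:partials} and~\ref{l:homotopy}.
\end{proof}

\begin{remark}
For a linear factorization of a quadric, the choice $k=2$ and $\lambda=\ii$ gives $N\geqslant2^{n/2-1}$. When $n$ is even, the spinor factorizations attain this bound.
\end{remark}

\begin{corollary}\label{cor:size}
The following statements hold.
\begin{enumerate}
\item If $F$ is reduced and $F^0$ is generated in a single degree, then $2N\geqslant d^{-1/3}(1.14)^n$.
\item If $z^d-1$ does not divide $\chi_F(z)$ in $\Z[z,z^{-1}]$, then $2N\geqslant(8/\pi)^{n/4d}$.
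\end{enumerate}
\end{corollary}

\begin{proof}
For (1), shift the grading so that $F^0=Q^N$. Since $F$ is reduced, $1\leqslant b_j\leqslant d-1$ for all $j$. Take $k=7$ and $\lambda=e^{2\pi\ii/7d}$. The real part of $\chi_F(\lambda^7)$ is $\sum_j2\sin^2(\pi b_j/d)\geqslant8N/d^2$, and $|1-\lambda|\leqslant2\pi/7d$. Theorem~\ref{t:size} gives $(2N)^6\geqslant4d^{-2}(7/\pi)^n$, and $7/\pi>(1.14)^6$.

For (2), the Laurent polynomial $\chi_F$ is nonzero at some $d$th root of unity. That value is an algebraic integer, so one of its conjugates has absolute value at least one. As $\chi_F(1)=0$, we get $|\chi_F(e^{2\pi\ii j/d})|\geqslant1$ for some integer $j$ with $0<|j|\leqslant d/2$. Take $k=4d$ and $\lambda=e^{2\pi\ii j/kd}$. Then $|1-\lambda|\leqslant\pi/4d$, and Theorem~\ref{t:size} gives $1\leqslant(2N)^{4d}(\pi/8)^n$.
\end{proof}

\subsection{Forms of even degree}\label{subsec:even}

In even degree it is enough to know that a certain trace is an integer.

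\begin{proof}[Proof of Theorem~\ref{intro:even}]
There is nothing to prove if $\sigma(f)\leqslant2$. Otherwise, by \ref{c:reduction}, it suffices to work in the setting of Notation~\ref{n:main} and show that $2^{\lceil n/2\rceil-1}$ divides the size $N$ of any linear matrix factorization $F$.

Form $P$ with $k=2$ and $\omega=-1$. As $d$ is even, \eqref{e:scaling} shows that the involution $\tau_{-1}$ commutes with $\del$. Lemma~\ref{l:variables} gives
\[
2^n\str\big(\tau_{-1}\mid H(P)\big)=\chi_F(-1)^2=4N^2\,.
\]
The supertrace of an involution is an integer, so $2^{\lceil n/2\rceil}$ divides $2N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The rank of an Ulrich bundle}\label{sec:rank}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Theorem~\ref{t:size} bounds $N=rd$, and so it says nothing about $r$ when $d$ is very large. In this section we replace the factor $N^k$ in the upper bound for $h(P)$ by $r^k$, at the cost of a polynomial in $n$.

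\begin{notation}\label{n:slice}
Let $F$ be a linear matrix factorization of size $N=rd$, with Ulrich bundle $\cE$. Fix $k$ with $2\leqslant k\leqslant n-2$, and let $P$ be the complex of \ref{c:P} for $\omega=e^{2\pi\ii/k}$. Set
\[
s=n-k-2\qquad\text{and}\qquad b=(n+k)d\,.
\]
Since $J$ is $\m$-primary, the span of the partial derivatives has a basis $g_1,\dots,g_n$ such that $f,g_1,\dots,g_s$ is a regular sequence. Set
\[
T=Q/(g_1,\dots,g_s)\,,\qquad Y=\operatorname{Proj}T\,,\qquad Z=X\cap Y\,,\qquad\cF=(\cE|_Z)^{\otimes k}\,.
\]
Thus $Y$ is a complete intersection of dimension $k+1$, and $Z$ is a complete intersection of dimension $k$ and degree $d(d-1)^s$.
\end{notation}

\subsection{Reduction to a linear complex}

Let $L_i$ be the part of $P\otimes_QT$ having exactly $i$ odd tensor factors. It is a direct sum of copies of $T(-i)$, and $\alpha$ defines a complex
\[
L\colon\quad0\to L_k\to L_{k-1}\to\dots\to L_0\to0\,.
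\]
This is the $k$th tensor power of $A\colon T(-1)^N\to T^N$.

\begin{lemma}\label{l:linear}
There is an inequality
\[
2^sh(P)\leqslant\sum_{t=0}^{b-1}\sum_{i=0}^k\dim_\C H_i(L)_t\,.
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:partials} and~\ref{l:homotopy}, the left side equals $h(P\otimes_QT)$.

Assign the \emph{weight} $2t-id$ to an element of internal degree $t$ with $i$ odd factors. The operator $\alpha$ sends $(i,t)$ to $(i-1,t)$, and $\beta$ sends it to $(i+1,t+d)$. Both raise the weight by $d$, and each weight space is finite-dimensional. For $u\neq0$, the differential $\alpha+u\beta$ is conjugate to $\del$ by \eqref{e:scaling}. Its rank on a weight space can only drop at $u=0$. Therefore the part of weight $w$ satisfies
\begin{equation}\label{e:semicontinuity}
\dim_\C H(P\otimes_QT)_w\leqslant\sum_{2t-id=w}\dim_\C H_i(L)_t\,.
\end{equation}

By Lemma~\ref{l:partials}, $H(P\otimes_QT)$ embeds in $H(P/JP)$, and the embedding preserves weights. The component of $P/JP$ indexed by $(i,t)$ is nonzero only if $t\leqslant n(d-2)+i$, and then its weight is at most
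\[
2n(d-2)+i(2-d)\leqslant2n(d-2)\,.
\]
Hence it suffices to sum \eqref{e:semicontinuity} over $w\leqslant2n(d-2)$. The degrees that then occur satisfy $0\leqslant t\leqslant n(d-2)+kd/2<b$.
\end{proof}

\subsection{Homology of the linear complex}

In this subsection we bound the homology of $L$ by means of the bundle $\cF$, whose rank is only $r^k$.

\begin{lemma}\label{l:sheaf}
For each integer $t$,
\[
\sum_{i=0}^k\dim_\C H_i(L)_t\leqslant\sum_{j=0}^{k-1}\binom{k-1}{j}\sum_{q=0}^kh^q\big(Z,\cF(t-jd)\big)\,.
\]
\end{lemma}

\begin{proof}
Let $\cL$ be the complex of sheaves on $Y$ associated to $L$, with $\cL_i$ in cohomological degree $-i$. For every $u$ we have $H^0(Y,\cO_Y(u))=T_u$, and $H^q(Y,\cO_Y(u))=0$ for $0<q<k+1$. In the spectral sequence with terms $H^q(Y,\cL_i(t))$, the row $q=0$ lies in total degrees at most zero, and the row $q=k+1$ lies in total degrees at least one. No differential can lead from the second of these rows to the first. Hence
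\[
H_i(L)_t\cong\mathbb H^{-i}\big(Y,\cL(t)\big)\qquad\text{for }i\geqslant0\,.
\]

We next compute the homology sheaves of $\cL$. Since $f$ is regular on $T$, the complex $\cO_Y(-1)^N\to\cO_Y^N$ resolves $\cE|_Z$. Applying this to one tensor factor, we see that $\cL$ is quasi-isomorphic to
\[
\cE|_Z\otimes_{\cO_Z}\big(\cO_Z(-1)^N\xra{A}\cO_Z^N\big)^{\otimes(k-1)}\,.
\]
By \ref{c:ulrich}, the complex in parentheses is locally split, with homology $\cE|_Z$ in degree zero and $\cE|_Z(-d)$ in degree one. By the K\"unneth formula, the $j$th homology sheaf of $\cL$ is a direct sum of $\binom{k-1}j$ copies of $\cF(-jd)$. The other hypercohomology spectral sequence now gives the inequality.
\end{proof}

\begin{lemma}\label{l:cohomology}
For all $q$, and all $t$ with $-kd<t\leqslant b$,
\[
h^q\big(Z,\cF(t)\big)\leqslant r^k\,d^{s+1}\big((n+2k)d\big)^k\,.
\]
\end{lemma}

\begin{proof}
Choose a finite linear projection $\nu\colon Z\to\PP^k$. As $T/(f)$ is Cohen--Macaulay, $\nu$ is flat and $\nu_*\cO_Z$ is a direct sum of line bundles of nonpositive degree. Thus $\cV=\nu_*\cF$ is a vector bundle of rank $r^kd(d-1)^s$, and its twists have the same cohomology as those of $\cF$. By \ref{c:ulrich}, $\cF$ is a subbundle of a direct sum of copies of $\cO_Z(k(d-1))$. It follows that $\cV$ is a subbundle of a direct sum of line bundles of degree at most $a=kd-1$.

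We claim that $\cV$ is $b$-regular. Since $d\geqslant2$, the $i$th term of the resolution \eqref{e:periodic} is a sum of line bundles of degree at least $-id/2$. Restricting to $Z$ and taking the $k$th tensor power, we get a resolution $\mathcal G_\bullet$ of $\cF$ with the same property. The sheaves $\cO_Z(u)$ have no cohomology in degrees strictly between $0$ and $k$, nor above $k$. So, for $1\leqslant q\leqslant k$, the group $H^q(Z,\cF(t))$ vanishes whenever $H^k(Z,\mathcal G_{k-q}(t))$ does.

The dualizing sheaf of $Z$ is $\cO_Z(d+s(d-1)-n)$, and hence $H^k(Z,\cO_Z(u))=0$ for $u\geqslant(s+1)d=(n-k-1)d$. Consequently $H^q(Z,\cF(t))=0$ for $q\geqslant1$ and $t\geqslant nd$. As $b-k\geqslant nd$, the claim follows.

Now apply Lemma~\ref{l:bundle}, noting that $a+b+1=(n+2k)d$.
\end{proof}

\subsection{The lower bound}\label{subsec:main}

We can now assemble the estimates.

\begin{theorem}\label{t:rank}
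Let $\cE$ be an Ulrich bundle of rank $r$ on a smooth hypersurface of degree at least two in $\PP^{n-1}$. For each integer $k$ with $2\leqslant k\leqslant n-2$,
\[
r^{k-1}\geqslant\frac{(k/\pi)^n}{2^{2k-1}(k+1)(n+2k)^{k+1}}\,.
\]
\end{theorem}

\begin{proof}
Adopt Notation~\ref{n:slice}. If $0\leqslant t<b$ and $0\leqslant j<k$, then $t-jd$ lies in the range covered by Lemma~\ref{l:cohomology}. Thus Lemmas~\ref{l:linear}, \ref{l:sheaf}, and~\ref{l:cohomology} yield
\[
2^sh(P)\leqslant b\cdot2^{k-1}(k+1)\cdot r^kd^{s+1}\big((n+2k)d\big)^k\,.
\]
Using $b\leqslant(n+2k)d$ and $s+k+2=n$, we obtain
\begin{equation}\label{e:upper}
h(P)\leqslant2^{2k+1}(k+1)(n+2k)^{k+1}\,r^k\Big(\frac d2\Big)^n\,.
\end{equation}

On the other hand, take $\lambda=e^{2\pi\ii/kd}$. Then $|\chi_F(\lambda^k)|=2rd\sin(\pi/d)\geqslant4r$ and $|1-\lambda|\leqslant2\pi/kd$. Proposition~\ref{p:lower} gives
\begin{equation}\label{e:lower}
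h(P)\geqslant4r\Big(\frac{kd}{2\pi}\Big)^n\,.
\end{equation}
The theorem follows by comparing \eqref{e:upper} with \eqref{e:lower}; the powers of $d$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
If $\sigma\leqslant8$, the asserted bound is less than one. If $\sigma\geqslant9$, then by \ref{c:reduction} we may apply Theorem~\ref{t:rank} with $n=\sigma$, $r=\uc(f)$, and $k=7$. This gives
\[
\uc(f)^6\geqslant\frac{(7/\pi)^\sigma}{2^{16}(\sigma+14)^8}\,.
\]
It remains to note that $7/\pi>(1.14)^6$ and $2^{16}<7^6$.
\end{proof}

Theorem~\ref{intro:main} overtakes the linear bounds only in large dimension. For nonlinear factorizations, our method gives no information when $\chi_F$ vanishes at every $d$th root of unity. This leaves the following weak form of the conjecture in \cite{BGS}.

\begin{question}
Is there a constant $c>1$ such that every reduced graded matrix factorization of every form $f$ as in Notation~\ref{n:main} has size at least $c^n$?
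\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The permanent}\label{sec:permanent}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The partial derivatives of $\per_m$ are the permanents of the $(m-1)\times(m-1)$ submatrices. Let $\Sigma_m\subseteq\C^{m\times m}$ be their common zero set, so that $\sigma(\per_m)$ is the codimension of $\Sigma_m$. In this section we show that this codimension grows linearly with $m$. We write $[p]=\{1,\dots,p\}$.

\subsection{Rectangular permanents}

We begin with the equations to which those of $\Sigma_m$ will be degenerated.

\begin{chunk}\label{c:rectangular}
Let $U$ be a $c\times p$ matrix of variables, where $c<p$. For $I\subseteq[c]$ and $b\in[p]$, set
\[
u_{I,b}=\sum_\phi\prod_{i\in I}U_{i,\phi(i)}\,,
\]
where $\phi$ runs over the injective maps $I\to[p]\smallsetminus\{b\}$. In particular, $u_{\varnothing,b}=1$.
\end{chunk}

The next lemma reduces to the known dimension of the singular locus of an elementary symmetric polynomial; see \cite{CKSV}. We include the argument.

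\begin{lemma}\label{l:rectangular}
If $I\subseteq[c]$ has $\ell\geqslant1$ elements, then the common zero set of $u_{I,1},\dots,u_{I,p}$ has codimension at least $p-\ell+1$.
\end{lemma}

\begin{proof}
Every component of this set is a cone, and so it meets the $p$-dimensional linear space of matrices all of whose rows equal one vector $y=(y_1,\dots,y_p)$. It therefore suffices to show that the intersection has dimension at most $\ell-1$.

Let $e_j$ denote the $j$th elementary symmetric polynomial, and let $y_{\hat b}$ be $y$ with the entry $y_b$ deleted. On the linear space above, $u_{I,b}=\ell!\,e_\ell(y_{\hat b})$. Suppose these all vanish. Since $\sum_be_\ell(y_{\hat b})=(p-\ell)e_\ell(y)$, we have $e_\ell(y)=0$. Thus for every $b$,
\[
0=e_\ell(y_{\hat b})=\sum_{j=1}^{\ell}(-y_b)^je_{\ell-j}(y)\,.
\]
The coefficient of $y_b^\ell$ on the right is $\pm1$. Hence the $\ell-1$ numbers $e_1(y),\dots,e_{\ell-1}(y)$ determine $y$ up to finitely many choices.
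\end{proof}

\subsection{The singular locus}

We now carry out the specialization described in the introduction.

\begin{theorem}\label{t:singular}
For each $m\geqslant2$, the codimension of $\Sigma_m$ is greater than $m/3$.
\end{theorem}

\begin{proof}
Suppose that $\Sigma_m$ has an irreducible component of codimension $c$ with $3c\leqslant m$. Then $c\geqslant1$, and $p=m-c$ is at least $2c$.

\smallskip\noindent\emph{Step 1: Isolating a block.}
The function field of the component has a transcendence basis consisting of all but $c$ of the matrix entries. After permuting rows and columns, we may assume that the $c$ exceptional entries lie in the block $W$ of
\[
M=\begin{bmatrix}W&U\\V&G\end{bmatrix},
\]
where $W$ has size $c\times c$ and $G$ has size $p\times p$. The projection of the component that forgets the exceptional entries is dominant. Assign general values to the remaining entries of $W$. This produces a $c$-dimensional affine space $\mathcal W\subseteq\C^{c\times c}$ with the following property: for general $(U,V,G)$, there exists $W\in\mathcal W$ such that $M\in\Sigma_m$.

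\smallskip\noindent\emph{Step 2: Compactifying the choices of $W$.}
For $a,b\in[p]$, consider the permanent of $M$ with row $c+a$ and column $c+b$ deleted. Sort its terms according to the set $I\subseteq[c]$ of rows that use an entry of $U$, and the set $K\subseteq[c]$ of columns that use an entry of $V$. This expresses the permanent as
\begin{equation}\label{e:expansion}
\sum_{|I|=|K|}z_{I,K}\,\Phi^{a,b}_{I,K}(U,V,G)\,.
\end{equation}
Here $z_{I,K}$ is the permanent of $W$ with rows $I$ and columns $K$ deleted, and
\[
\Phi^{a,b}_{I,K}=\per\begin{bmatrix}0&U_{I,\hat b}\\V_{\hat a,K}&G_{\hat a,\hat b}\end{bmatrix},
\]
where the subscripts list the rows and columns retained and $\hat a=[p]\smallsetminus\{a\}$.

As $z_{[c],[c]}=1$, the vector $z=(z_{I,K})$ defines a morphism from $\mathcal W$ to a projective space. Let $\Gamma$ be the closure of its image, so $\dim\Gamma\leqslant c$. The expressions \eqref{e:expansion}, for all $a$ and $b$, define a closed subset of the product of $\Gamma$ with the space of triples $(U,V,G)$. Its projection to the second factor is closed because $\Gamma$ is projective, and is dense by Step~1. Hence this projection is surjective.

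Now fix $G=\mathbf 1$, the matrix all of whose entries are one. The corresponding closed subset of $\Gamma\times\C^{2cp}$ still surjects onto the space $\C^{2cp}$ of pairs $(U,V)$, so it has dimension at least $2cp$. One of its fibers over $\Gamma$ then has dimension at least $2cp-c$. In other words, there is a nonzero constant vector $z$ such that the ideal
\[
\mathfrak a=\Big(\sum_{I,K}z_{I,K}\,\Phi^{a,b}_{I,K}(U,V,\mathbf 1)\ :\ a,b\in[p]\Big)\subseteq\C[U,V]
\]
is proper and has height at most $c$.

\smallskip\noindent\emph{Step 3: Passing to initial forms.}
Let $v_{K,a}$ be the polynomials of \ref{c:rectangular} formed from the transpose of $V$. If $|I|=|K|=\ell$, then
\[
\Phi^{a,b}_{I,K}(U,V,\mathbf 1)=(p-1-\ell)!\;u_{I,b}\,v_{K,a}\,.
\]
Indeed, once the entries from $U$ and $V$ are chosen, there remain $p-1-\ell$ rows and columns of $G$, and these may be matched arbitrarily.

Give weight $2^i$ to the variables in the $i$th row of $U$, and weight $2^{c+i}$ to those in the $i$th column of $V$. Then $u_{I,b}v_{K,a}$ is homogeneous. Its weight is independent of $a$ and $b$, and it determines $(I,K)$. Let $(I,K)$ be the pair of greatest weight with $z_{I,K}\neq0$, and set $\ell=|I|$. The ideal $\operatorname{in}(\mathfrak a)$ of forms of highest weight contains $u_{I,b}v_{K,a}$ for all $a$ and $b$. Since the weights are positive, $\operatorname{in}(\mathfrak a)$ is proper and has the same height as $\mathfrak a$. In particular, $\ell\geqslant1$.

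At a zero of $\operatorname{in}(\mathfrak a)$, either all of the $u_{I,b}$ vanish or all of the $v_{K,a}$ vanish. By Lemma~\ref{l:rectangular}, the height of $\operatorname{in}(\mathfrak a)$ is at least
\[
p-\ell+1\geqslant p-c+1\geqslant c+1\,.
\]
This contradicts Step~2.
\end{proof}

\subsection{Ulrich complexity of the permanent}

The following corollary completes the proof of Theorem~\ref{intro:permanent}.

\begin{corollary}\label{cor:permanent}
For each $m\geqslant2$,
\[
\uc(\per_m)\geqslant\frac{(1.14)^{m/3}}{7\,(m^2+14)^{4/3}}\,.
\]
In particular, $\uc(\per_m)\geqslant(1.04)^m$ for all sufficiently large $m$. If $m\equiv2\pmod4$, then $\uc(\per_m)\geqslant2^{m/6-2}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{t:singular}, $m/3<\sigma(\per_m)\leqslant m^2$. The first assertion now follows from Theorem~\ref{intro:main}, the second from the inequality $(1.04)^3<1.14$, and the third from Theorem~\ref{intro:even}.
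\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{An estimate on projective space}\label{appendix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This appendix proves the estimate used in Lemma~\ref{l:cohomology}. A subbundle is understood to have a locally free quotient, and regularity is meant in the sense of Castelnuovo and Mumford.

\begin{applemma}\label{l:bundle}
Let $a,b\geqslant0$ be integers. Let $\cV$ be a $b$-regular vector bundle on $\PP^k$ that is a subbundle of a direct sum of line bundles of degree at most $a$. Then
\[
h^q\big(\PP^k,\cV(t)\big)\leqslant(a+b+1)^k\rank\cV\qquad\text{for all }q\text{ and all }-a\leqslant t\leqslant b\,.
\]
\end{applemma}

\begin{proof}
We induct on $k$; the case $k=0$ is clear. Let $k\geqslant1$, and let $\cV'$ be the restriction of $\cV$ to a hyperplane. It satisfies the same hypotheses, and there are exact sequences
\[
0\to\cV(u-1)\to\cV(u)\to\cV'(u)\to0\,.
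\]
We have $H^0(\cV(-a-1))=0$, and $H^q(\cV(b))=0$ for $q\geqslant1$. Therefore
\[
h^0(\cV(t))\leqslant\sum_{u=-a}^th^0(\cV'(u))\qquad\text{and}\qquad h^q(\cV(t))\leqslant\sum_{u=t+1}^bh^{q-1}(\cV'(u))\quad\text{for }q\geqslant1\,.
\]
Each sum has at most $a+b+1$ terms, and the inductive hypothesis applies to every term.
\end{proof}

\end{document}
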